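\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[english]{babel}

\newtheorem{lem}{Lemma}[section]
\newtheorem{rem}[lem]{Remark}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{theo}[lem]{Theorem}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbf{P}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\un}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}

\title{\textbf{On the positive recurrence of a\\ vertex-reinforced random walk}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the vertex-reinforced random walk on $\Z$ when the weight of a site visited $k$ times grows like $k^\alpha$, with $\frac12<\alpha<1$. We prove that this walk is almost surely positive recurrent: its empirical occupation measure converges to a random probability measure which charges every site. This fails for $\alpha\le\frac12$. We also show that the maximum of the walk at time $n$ is $\log\log n/\log\frac{\alpha}{1-\alpha}$, up to a bounded error.
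\end{abstract}

\bigskip
{\small\noindent{\bf A.M.S. Classification. }60K35, 60F15, 37L60}

\section{Introduction}

Vertex-reinforced random walks were introduced by Pemantle \cite{Pem}. Such a walk moves on a graph and favours the neighbours that it has often visited. On $\Z$, linear or stronger reinforcement traps the walk on a finite set. For sublinear power weights the range is infinite, and research has centred on whether the walk is recurrent. Our purpose is to find the proportion of time it spends at each site. We show that, above the square-root threshold, every site receives a positive proportion.

Here is the model. Fix a weight function $w:\{0,1,2,\ldots\}\to(0,\infty)$. The walk $X=(X_n)_{n\ge0}$ starts from $0$, and its local time at $x$ is
\[
L_n(x)=\sharp\{0\le m\le n,\ X_m=x\}.
\]
On the event $\{X_n=x\}$, the next step has law
\[
\P\{X_{n+1}=x\pm1\mid X_0,\ldots,X_n\}=\frac{w(L_n(x\pm1))}{w(L_n(x-1))+w(L_n(x+1))}.
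\]
When $w(k)$ behaves like $k^\alpha$, there is a phase transition at $\alpha=1$.
\begin{itemize}
\item If $\alpha>1$, the walk ends up on two sites (Volkov \cite{Vol}).
\item If $w(k)=k+1$, it ends up on five sites. Pemantle and Volkov \cite{PV} proved this with positive probability, and Tarr\`es \cite{Tar} with probability one.
\item If $\alpha<1$, its range is almost surely infinite \cite{Vol}.
\end{itemize}
In the last case, Volkov asked whether every site is visited infinitely often. This question has been answered in two stages.
\begin{itemize}
\item For $\alpha<\frac12$, Schapira \cite{Sch} obtained a zero-one law. Recurrence for non-decreasing weights was then proved by Chen and Kozma \cite{CK} and by Singh \cite{Sin}.
\item For power weights with any exponent $\alpha<1$, recurrence is proved in the recent preprint \cite{Rec}.
\end{itemize}
Recurrence does not tell us how often the walk returns, or how fast it spreads. Concentration of the occupation measure under sublinear reinforcement has been investigated on regular trees by Koo and Ju \cite{KJ}. On $\Z$ with $\frac12<\alpha<1$ we know of no published answer to either question, and we settle both.

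We assume that $w$ is non-decreasing, that $w(0)<w(1)$, and that
\begin{equation}\label{H}
w(k)=k^\alpha\big(1+O(k^{-\eta})\big)\quad\text{for some $\alpha\in(\tfrac12,1)$ and $\eta>0$.}
\end{equation}
This covers $w(k)=(k+a)^\alpha$ for every $a>0$. Set
\[
p=\frac{\alpha}{1-\alpha}>1 .
\]

\begin{theo}\label{T1}
Almost surely, there is a probability measure $v$ on $\Z$, with $v_x>0$ for every $x$, such that
\[
\sum_{x\in\Z}\Big|\frac{L_n(x)}{n}-v_x\Big|\underset{n\to\infty}{\longrightarrow}0 .
\]
For some $\lambda>0$, this measure satisfies
\begin{equation}\label{eqv}
v_x^{1-\alpha}=\lambda\,(v_{x-1}^\alpha+v_{x+1}^\alpha)\qquad\text{for all }x\in\Z .
\end{equation}
Moreover, $p^{-|x|}\log v_x$ has a finite negative limit as $x\to+\infty$ and as $x\to-\infty$.
\end{theo}

For $\alpha\le\frac12$ the conclusion holds with probability zero (Remark \ref{sharp}). The model therefore has a second phase transition, at $\alpha=\frac12$. The doubly exponential tails of $v$ suggest that new sites are discovered extremely slowly, and our second result gives the exact rate.

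\begin{theo}\label{T2}
Almost surely, as $n\to\infty$,
\[
\max_{m\le n}X_m=\frac{\log\log n}{\log p}+O(1)
\qquad\text{and}\qquad
\min_{m\le n}X_m=-\frac{\log\log n}{\log p}+O(1).
\]
\end{theo}

The proofs do not use the recurrence results quoted above. On a finite graph, one usually compares the occupation measure with a differential equation (Pemantle \cite{Pem}, Bena\"im \cite{Ben}). Two difficulties appear on $\Z$. The walk may stay for a long time on one side of a rarely visited site, so that no averaging takes place. Also, the region where the local time piles up might drift slowly to infinity.

In Section 2 we remove the first difficulty by giving each site its own clock. Read in these clocks, the local times solve one differential system, up to exponentially small errors. The martingales used there are related to those of \cite{PV,Tar}, and Lemma \ref{total} is a variant of the supermartingale argument of Davis \cite{Dav} used in \cite{CK,Sin}. In Section 3 we prove that the solution converges, which removes the second difficulty and yields Theorem \ref{T1}. The change of variables and the energy are adapted from the work of Giga and Kohn \cite{GK} on blow-up. The convergence result is a lattice counterpart of a theorem of F\"oldes and Pol\'a\v{c}ik \cite{FP}, and the idea of exploiting the one-dimensional nature of the set of equilibria is that of Hale and Raugel \cite{HR}. Section 4 contains the proof of Theorem \ref{T2}.

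\section{An associated system of differential equations}

We write $w_n(x)=w(L_n(x))$, and assume without loss of generality that $\eta<1-\alpha$. Note that
\[
1-\alpha=\frac1{p+1},\qquad \alpha=\frac p{p+1},\qquad 2\alpha-1=\frac{p-1}{p+1}.
\]
The letters $c$ and $C$ denote positive constants whose values may change from line to line. In particular, $c(1+k)^\alpha\le w(k)\le C(1+k)^\alpha$.

We give a visit to $x$ at time $m$ the duration $1/\big(w_m(x)(w_m(x-1)+w_m(x+1))\big)$. The time remaining on the clock of $x$ at step $n$ is then
\[
r_n(x)=\sum_{m\ge n}\frac{\un_{\{X_m=x\}}}{w_m(x)\,\big(w_m(x-1)+w_m(x+1)\big)},
\]
and its total time is $\sigma_x=r_0(x)$. These quantities depend on the future of the walk. They are finite because $\alpha>\frac12$.

\begin{lem}\label{typeI}
Let $M$ be the largest of $L_n(x-1)$, $L_n(x)$ and $L_n(x+1)$. Then
\[
r_n(x)\le C(1+M)^{1-2\alpha}\qquad\text{and}\qquad r_n(x)-r_{n+1}(x)\le C(1+M)^{-\alpha}.
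\]
\end{lem}

\begin{proof}
The second bound is immediate. At the $k$-th visit to $x$, its two neighbours have received at least $k-1$ visits between them. If this visit occurs at a time $m\ge n$, its duration is therefore at most $Ck^{-\alpha}\max(k,M)^{-\alpha}$. Summing over $k\geq 1$ gives the first bound.
\end{proof}

The next lemma says that two neighbouring clocks almost agree as soon as one of the two local times is large.

\begin{lem}\label{sync}
Let $\nu>0$. Almost surely there is $\Lambda<\infty$ such that, for all $n$ and all neighbours $x,y$ with $M=\max(L_n(x),L_n(y))\ge1$,
\[
|r_n(x)-r_n(y)|\le\Lambda\,(|x|+M)^\nu M^{-\alpha}.
\]
\end{lem}

\begin{proof}
For neighbours $x,y$, put
\[
q_n(x,y)=\sum_{m\ge n}\frac{\un_{\{X_m=x,\,X_{m+1}=y\}}}{w_m(x)w_m(y)} .
\]
The crossings of the edge $\{x,y\}$ alternate in direction, and $w_m(x)w_m(y)$ is non-decreasing in $m$. Hence
\begin{equation}\label{alt}
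|q_n(x,y)-q_n(y,x)|\le\frac1{w_n(x)w_n(y)}\le CM^{-\alpha}.
\end{equation}
On the other hand,
\begin{equation}\label{mart}
q_n(x,y)-r_n(x)=N_\infty-N_n,
\end{equation}
where $N$ is the martingale started at $0$ with increments
\[
N_{m+1}-N_m=\frac{\un_{\{X_m=x\}}}{w_m(x)}\left(\frac{\un_{\{X_{m+1}=y\}}}{w_m(y)}-\frac1{w_m(x-1)+w_m(x+1)}\right).
\]
Whichever neighbour is chosen, we have
\[
|N_{m+1}-N_m|\le\frac{\un_{\{X_m=x\}}}{w_m(x)\,\max\big(w_m(y),\,w_m(X_{m+1})\big)} .
\]
Since $\sum_k w(k)^{-2}<\infty$, the martingale $N$ is bounded in $L^2$.

Fix $M\ge1$, and let $T$ be the first time at which $x$ or $y$ has local time $M$. If $y$ does, the sum of the squared increments after $T$ is at most $w(M)^{-2}\sum_kw(k)^{-2}$, because successive visits to $x$ see different values of the local time at $x$. If $x$ does, this sum is at most $2w(M)^{-2}\sum_kw(k)^{-2}$, because successive jumps to a given neighbour see different values of the local time there. By the Burkholder--Davis--Gundy inequality, for every $b\ge2$,
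\[
\E\Big[\un_{\{T<\infty\}}\sup_{n\ge T}|N_\infty-N_n|^b\Big]\le C_b\,M^{-\alpha b}.
\]
Choose $b>2/\nu$, multiply by $M^{\alpha b}(|x|+M)^{-\nu b}$, and sum over $x$, $y=x\pm1$ and $M$. The sum is finite. So the stated bound holds almost surely for $|q_n(x,y)-r_n(x)|$, and likewise for $|q_n(y,x)-r_n(y)|$. We conclude with (\ref{alt}).
\end{proof}

We also need the clocks of distant sites to be short. For $x\ge1$, let $J_x$ be the local time at $x-1$ when $x$ is first visited, with $J_x=\infty$ if this never happens. Define $J_{-x}$ symmetrically. Considering the first visit to $x$ and using Lemma \ref{typeI}, we get
\begin{equation}\label{sigJ}
cJ_x^{-\alpha}\le\sigma_x\le CJ_x^{1-2\alpha}.
\end{equation}

\begin{lem}\label{total}
\begin{itemize}
\item If $T$ is a finite stopping time with $X_T=0$, then $\E[r_T(x)]\le\E[r_T(0)]$ for all $x$.
\item There is $\kappa>0$ such that, almost surely, $\sup_x|x|^\kappa\sigma_x<\infty$. Also, almost surely, $J_x\to\infty$ as $|x|\to\infty$.
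\end{itemize}
\end{lem}

\begin{proof}
By symmetry we consider $x\ge0$. The first crossing of $\{x,x+1\}$ after time $T$, if there is one, is to the right. Thus $q_T(x,x+1)\ge q_T(x+1,x)$, and (\ref{mart}) gives
\begin{equation}\label{drop}
\E[r_T(x)]-\E[r_T(x+1)]=\E[q_T(x,x+1)-q_T(x+1,x)]\ge0 .
\end{equation}
This proves the first point.

Now take $T=0$ and set $e_x=\E[\sigma_x]$. The first crossing of the edge contributes $1/(w(J_{x+1})w(0))$ to $q_0(x,x+1)$. The first return contributes at most $1/(w(J_{x+1})w(1))$ to $q_0(x+1,x)$. Later crossings pair off with non-negative differences. Let $b=\alpha/(2\alpha-1)>1$. Since $w(0)<w(1)$, (\ref{drop}) and (\ref{sigJ}) yield
\[
e_x-e_{x+1}\ge c\,\E[J_{x+1}^{-\alpha}]\ge c\,\E[\sigma_{x+1}^b].
\]
Consequently $\sum_xJ_x^{-\alpha}<\infty$ almost surely, so that $J_x\to\infty$. We also get $\sum_{x>K}\E[\sigma_x^b]\le Ce_K$ for every $K\ge 0$. As $(e_x)$ is non-increasing, Jensen's inequality gives $Ke_K^b\le Ce_0$. Hence
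\[
\P\Big\{\sup_{x>K}\sigma_x>K^{-\kappa}\Big\}\le CK^{\kappa b-1/b}.
\]
Take $\kappa=1/(2b^2)$ and apply the Borel--Cantelli lemma along $K=2^j$.
\end{proof}

From now on we fix a trajectory for which the almost sure statements of Lemmas \ref{sync} and \ref{total} hold (for all $\nu>0$). Constants may depend on this trajectory, but not on the time or the site.

Let $W(k)=\sum_{j=1}^k1/w(j)$. By (\ref{H}),
\begin{equation}\label{wW}
W(k)\sim\frac{k^{1-\alpha}}{1-\alpha},\qquad w(k)=\big((1-\alpha)W(k)\big)^p+O\big((1+k)^{\alpha-\eta}\big).
\end{equation}
We now regard $W(L(x))$ as a function of the time $\rho>0$ remaining on the clock of $x$. Set $u_x(\rho)=0$ for $\rho\ge\sigma_x$. If the $k$-th visit to $x$ takes place at time $m$, let $u_x$ be affine on $[r_{m+1}(x),r_m(x)]$, with value $W(k-1)$ at the right end and $W(k)$ at the left end. These intervals cover $(0,\sigma_x]$, and inside each of them
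\begin{equation}\label{slope}
-u_x'(\rho)=w_m(x-1)+w_m(x+1).
\end{equation}
Finally, let $\gamma>0$ be given by $\gamma^{p-1}=(p-1)(1-\alpha)^p$, and define
\[
Z_x(t)=\gamma\,e^{-t}\,u_x\big(e^{-(p-1)t}\big).
\]
The coordinates of $Z(t)=(Z_x(t))_{x\in\Z}$ record the local times at different steps of the walk. When $r_n(x)>0$, we define $\tau_n(x)$ by $r_n(x)=e^{-(p-1)\tau_n(x)}$, so that
\begin{equation}\label{dict}
Z_x(\tau_n(x))=\gamma\,e^{-\tau_n(x)}\,W(L_{n-1}(x)).
\end{equation}
For a non-negative sequence $z$, put
\[
F(z)_x=z_{x-1}^p+z_{x+1}^p-z_x .
\]
Here is the main result of this section.

\begin{prop}\label{ode}
The map $t\mapsto Z(t)$ is bounded and Lipschitz from $[0,\infty)$ to $\ell^\infty(\Z)$. On each bounded time interval, only finitely many of its coordinates are non-zero. Moreover, there are $\delta\in(0,\frac14]$ and $\Lambda<\infty$ such that, for all $x$ and almost all $t\ge0$,
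\begin{equation}\label{system}
\dot Z_x(t)=F(Z(t))_x+g_x(t),\qquad |g_x(t)|\le\Lambda e^{-\delta t}.
\end{equation}
\end{prop}

\begin{proof}
Let $\rho=e^{-(p-1)t}$. If $\rho\le\sigma_x$, let $m=m(x,t)$ be the time such that $r_{m+1}(x)<\rho\le r_m(x)$, and for $y=x\pm1$ set
\[
\xi_{x,y}(t)=\gamma(p-1)e^{-pt}w_m(y).
\]
If $\rho>\sigma_x$, set $\xi_{x,y}(t)=0$. By (\ref{slope}), almost everywhere,
\[
\dot Z_x=\xi_{x,x-1}+\xi_{x,x+1}-Z_x .
\]
Since $r_m(x)\ge\rho$, Lemma \ref{typeI} bounds $L_m(x)$ and $L_m(x\pm1)$ by $Ce^{(p+1)t}$. Thus $Z$ and $\xi$ are bounded, and $Z$ is Lipschitz. By Lemma \ref{total}, $\sigma_x\ge\rho$ forces $|x|\le Ce^{Ct}$. This proves the claim on the support.

It remains to show that $\xi_{x,y}(t)-Z_y(t)^p$ is exponentially small. We may assume that $t$ is large. We may also assume that $|x|\le Ce^{Ct}$, since otherwise both terms vanish. Let $\beta=1/(4p)$, and call a local time \emph{$t$-large} if it is at least $e^{(p+1)(1-\beta)t}$. A $t$-large value $M$ satisfies $M^{-\alpha}\le\rho e^{-3t/4}$. So Lemma \ref{sync}, with $\nu$ small, gives for every $n$
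\begin{equation}\label{synct}
|r_n(x)-r_n(y)|\le C\rho\,e^{-t/2}\qquad\text{if $L_n(x)$ or $L_n(y)$ is $t$-large.}
\end{equation}
We distinguish two cases.

\medskip\noindent\underline{Case 1: $\rho\le\sigma_x$ and $L_m(y)$ is $t$-large.}
By (\ref{synct}) and the second bound of Lemma \ref{typeI}, $|r_m(y)-\rho|\le C\rho e^{-t/2}$. Hence $\tau_m(y)=t+O(e^{-t/2})$. Since $X_m\ne y$, formula (\ref{dict}) and the Lipschitz bound give
\[
\gamma e^{-t}W(L_m(y))=Z_y(t)+O(e^{-t/2}).
\]
By (\ref{wW}) and the choice of $\gamma$, we obtain
\[
\xi_{x,y}(t)=Z_y(t)^p+O\big(e^{-t/2}+e^{-(p+1)\eta t}\big).
\]

\noindent\underline{Case 2: all other situations.}
Then $\xi_{x,y}(t)\le Ce^{-t/4}$, and it is enough to check that $Z_y(t)<e^{-\beta t/2}$. Suppose not. By the Lipschitz bound, $Z_y(t')\ge\frac12e^{-\beta t/2}$ at the time $t'=t-ce^{-\beta t/2}$. Let $m'=m(y,t')$. Then $L_{m'}(y)\ge ce^{(p+1)(1-\beta/2)t}$, which is $t$-large, and
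\[
r_{m'}(y)\ge e^{-(p-1)t'}\ge\rho\,(1+ce^{-\beta t/2}).
\]
By (\ref{synct}), $r_{m'}(x)>\rho$. It follows that $\sigma_x>\rho$ and $m(x,t)\ge m'$. So we are in Case 1, a contradiction.
\end{proof}

The last lemma of this section transfers information from $Z$ back to the walk. It shows that a site where $Z$ is small has a neighbour with a much larger local time.

\begin{lem}\label{chain}
Suppose that $M=L_n(x)\ge2$, and let $M'=\max(L_n(x-1),L_n(x+1))$. There is a time $t$ with $\frac{\log M}{p+1}-C\le t\le C\log n$ such that
\[
Z_x(t)^{p-1}\ge c\,(M/M')^\alpha .
\]
In particular, $\|Z(t)\|_\infty$ does not tend to $0$.
\end{lem}

\begin{proof}
Let $m$ be the time of visit number $\lfloor M/2\rfloor+1$ to $x$, and let $t=\tau_m(x)$. Each visit to $x$ between times $m$ and $n$ lasts at least $1/(2w(M)w(M'))$. Together with Lemma \ref{typeI}, this gives
\[
cM^{1-\alpha}(M')^{-\alpha}\le r_m(x)\le CM^{1-2\alpha},
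\]
and the bounds on $t$ follow. By (\ref{dict}),
\[
Z_x(t)^{p-1}=\gamma^{p-1}r_m(x)\,W(\lfloor M/2\rfloor)^{p-1}\ge cM^{1-\alpha}(M')^{-\alpha}M^{2\alpha-1}=c\,(M/M')^\alpha.
\]
Finally, $\max_xL_n(x)\to\infty$. This is clear if the range is finite, and follows from $J_x\to\infty$ otherwise. Applying the inequality at a most visited site proves the last claim.
\end{proof}

\section{Study of $Z(t)$ for large $t$}

We now prove that $Z(t)$ converges. The argument is deterministic and uses only Proposition \ref{ode}. Let $\cE$ be the set of non-zero sequences $z\ge0$ that tend to $0$ at $\pm\infty$ and satisfy $F(z)=0$, that is,
\begin{equation}\label{rec}
z_x=z_{x-1}^p+z_{x+1}^p .
\end{equation}
A zero coordinate forces both of its neighbours to vanish, so the elements of $\cE$ are strictly positive. We begin by describing their tails.

\begin{lem}\label{zeta}
There are $\eps>0$ with $p\eps^{p-1}\le\frac14$, a number $a_0$, and a decreasing real-analytic bijection $\zeta:[a_0,\infty)\to(0,\eps]$ with the following properties.
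\begin{itemize}
\item The sequences $(z_j)_{j\ge0}$ with values in $(0,\eps]$ that satisfy (\ref{rec}) for all $j\ge1$ are exactly the sequences $(\zeta(a+j))_{j\ge0}$, $a\ge a_0$.
\item We have $\log\zeta(a)=-p^a+O(1)$, and
\[
cp^a\zeta(a)\le-\zeta'(a)\le Cp^a\zeta(a),\qquad|\zeta''(a)|\le Cp^{2a}\zeta(a).
\]
\end{itemize}
\end{lem}

\begin{proof}
We look for a solution of the form $z_j(u)=\exp(-p^jh_j(u))$, with $h_0(u)=u$. The recursion becomes
\[
h_j(u)=u-\sum_{i=1}^jp^{-i}\log\Big(1+\exp\big(-p^i(p^2h_{i+1}(u)-h_{i-1}(u))\big)\Big).
\]
Consider sequences $(h_j)$ of holomorphic functions on $\{\operatorname{Re}u>U\}$, real on the real axis, with $|h_j(u)-u|\le\frac12$. For such sequences,
\[
\operatorname{Re}(p^2h_{i+1}-h_{i-1})\ge(p^2-1)U-p^2 .
\]
So, for $U$ large, the right-hand side above defines a contraction of this set for the uniform norm. Let $(h_j)$ be the fixed point. The series converges uniformly, so $h_j$ tends to a holomorphic function $h$ with $|h(u)-u|\le\frac12$. By Cauchy's estimates, $|h'-1|\le\frac12$ and $|h''|\le1$ on $[U+1,\infty)$.

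Set $\eps=e^{-U-1}$. Taking $U$ large, we have $p\eps^{p-1}\le\frac14$, and $z_j(u)\le e^{-u}$ for all $u\ge U+1$. If two solutions with values in $(0,\eps]$ have the same first term, (\ref{rec}) shows that their uniform distance is at most half of itself. They therefore coincide. In particular, if $e^{-u'}=z_1(u)$, then $z_j(u')=z_{j+1}(u)$ for all $j$, whence $h(u')=ph(u)$. The function
\[
\zeta(a)=\exp\big(-h^{-1}(p^a)\big),\qquad\text{with }p^{a_0}=h(U+1),
\]
thus has the first property. The second follows from the bounds on $h$, $h'$ and $h''$.
\end{proof}

For $\theta\in\R$, set $z^\theta_x=\zeta(x-\theta)$ when $x\ge\theta+a_0$. Extend this sequence to the left by $z_{x-1}=(z_x-z_{x+1}^p)^{1/p}$, for as long as $z_x-z_{x+1}^p$ is positive. Each coordinate is analytic in $\theta$ on the open set where it is defined. By Lemma \ref{zeta},
\[
\cE=\{z^\theta,\ \theta\in\Theta\}
\]
for a set $\Theta\subset\R$ which is invariant under integer shifts. Since $\cE$ is invariant under reflection, there is an involution $\varphi$ of $\Theta$ such that $z^\theta_{-x}=z^{\varphi(\theta)}_x$. It satisfies $\varphi(\theta+1)=\varphi(\theta)-1$.

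We do not know whether $\Theta$ is always countable. The next lemma describes what happens if it is not.

\begin{lem}\label{dicho}
If $\Theta$ is uncountable, then $\Theta=\R$, the function $\varphi$ is analytic, and $\varphi'<0$.
\end{lem}

\begin{proof}
For $b\in\Z$, let $\Theta_b$ be the set of $\theta\in\Theta$ such that $z^\theta_x<\eps$ for all $x\le-b$. By Lemma \ref{zeta}, this condition is equivalent to $\varphi(\theta)<b-a_0$.

We first claim that if $\theta_0\in\Theta_b$ is not isolated in $\Theta_b$, then it is an interior point of $\Theta_b$ and $\varphi$ is analytic near $\theta_0$. Indeed, near $\theta_0$ we can write $z^\theta_{-b}=\zeta(a(\theta))$, with $a(\theta)>a_0$ analytic. The identity $z^\theta_{-b-1}=\zeta(a(\theta)+1)$ holds on $\Theta_b$ near $\theta_0$. By analyticity, it holds on a whole neighbourhood of $\theta_0$. There, the recursion gives $z^\theta_{-b-j}=\zeta(a(\theta)+j)$ for all $j\ge0$. So $\theta\in\Theta_b$ and $\varphi(\theta)=b-a(\theta)$, as claimed.

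Let $\cR$ be the union of the interiors of the sets $\Theta_b$. It is open and invariant under integer shifts. It is non-empty by the claim, because some $\Theta_b$ is uncountable. If $I\subset\cR$ is a bounded open interval, then $\varphi$ is continuous and injective on $I$, so $\varphi(I)$ is an open interval. On this interval $\varphi$ takes its values in $I$ and is thus bounded. Hence $\varphi(I)\subset\cR$.

Suppose that $\cR\ne\R$. Then all intervals contained in $\cR$ have length at most $1$. Let $I$ be a connected component of $\cR$ and $\theta_1$ an endpoint of $I$. As $\varphi(I)\subset\cR$, the function $\varphi$ is bounded on $I$. So $z^\theta_x\le\zeta(|x|-C)$ for all large $|x|$, uniformly in $\theta\in I$. Let $\theta\to\theta_1$ within $I$. The coordinates $z^\theta_x$ converge, by their definition for large $x$ and by the recursion for the others. The limit is a non-zero, non-negative solution of (\ref{rec}) with vanishing tails. It therefore lies in $\cE$ and equals $z^{\theta_1}$. Moreover, $I\cup\{\theta_1\}\subset\Theta_b$ for some $b$. By the claim, $\theta_1\in\cR$, which is absurd.

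Thus $\cR=\R$. Differentiating $\varphi(\varphi(\theta))=\theta$ shows that $\varphi'$ never vanishes. Since $\varphi(\theta+1)=\varphi(\theta)-1$, it is negative.
\end{proof}

We turn to the dynamics. We shall use the comparison principle for systems of the form
\[
\dot z_x=G(z_{x-1})+G(z_{x+1})-z_x+\Lambda e^{-\delta t},
\]
where $G$ is non-decreasing and Lipschitz. It states that a bounded subsolution $Z$ which starts below a non-negative supersolution $\bar Z$ stays below it. To see this, apply Gronwall's lemma to $\sup_x(Z_x-\bar Z_x)^+$. Define
\[
D(t)=\sup_x\,Z_x(t)^{p-1}F(Z(t))_x^2 .
\]

\begin{lem}\label{energy}
We have $\int_0^\infty D(t)\,dt<\infty$ and $\|F(Z(t))\|_\infty\to0$. If $t_i\to\infty$ and $k_i\in\Z$, then every coordinatewise limit of the sequences $(Z_{k_i+x}(t_i))_{x\in\Z}$ belongs to $\cE\cup\{0\}$.
\end{lem}

\begin{proof}
We first show that only $O(t)$ sites matter at time $t$. For a suitable constant $A$, the function $G(z)=z/4+A(z-\eps)^+$ dominates $z^p$ on the range of $Z$. Choose $T$ with $4\Lambda e^{-\delta T}\le\eps$. Since $\delta\le\frac14$, the function
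\[
\bar Z_x(t)=4\Lambda e^{-\delta t}+e^{(1+4A)(t-T)+k-x}
\]
is a supersolution for $t\ge T$. For $k$ large, it dominates $Z$ at time $T$. By comparison and symmetry, there is $C_0$ such that
\[
Y_x(t)=(Z_x(t)-C_0e^{-\delta t})^+
\]
vanishes for $|x|\ge C_0(1+t)$. Where $Y_x>0$, we have $\dot Y_x=F(Y)_x+O(e^{-\delta t})$.

Now set
\[
\mu(t)=\frac1{p+1}\sum_xY_x^{p+1},\qquad H(t)=p\mu(t)-\sum_xY_x^pY_{x+1}^p .
\]
Both are $O(1+t)$. Differentiating gives
\begin{align}
\dot H&=-p\sum_xY_x^{p-1}F(Y)_x^2+O\big((1+t)e^{-\delta t}\big),\label{dH}\\
\dot\mu&=(p-1)\mu-2H+O\big((1+t)e^{-\delta t}\big).\label{dmu}
\end{align}
By (\ref{dH}), $H$ has a limit in $[-\infty,\infty)$. Since $\mu$ grows at most linearly, (\ref{dmu}) implies
\[
\mu(t)=2\int_t^\infty e^{-(p-1)(t'-t)}H(t')\,dt'+o(1).
\]
As $\mu\ge0$, the limit of $H$ is finite, and then $\mu$ is bounded. So the sum in (\ref{dH}) is integrable in time. This sum dominates $D$ up to an exponentially small error, hence $D$ is integrable.

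The function $D$ is uniformly continuous, so it tends to $0$. Fix $a>0$, and suppose that $|F(Z(t))_x|\ge a$ for some $x$ at a large time $t$. Then $Z_x(t)<a$, and so $F(Z(t))_x\ge a$. During a further time $ca$ we have $F(Z)_x\ge a/2$ and $\dot Z_x\ge a/4$. At the end of this period $Z_x\ge ca^2$, which contradicts $D\to0$. Therefore $\|F(Z(t))\|_\infty\to0$.

Any coordinatewise limit $z$ thus solves (\ref{rec}). By Fatou's lemma and the bound on $\mu$, it satisfies $\sum_xz_x^{p+1}<\infty$.
\end{proof}

The following lemma is the heart of the proof. It says that at late times the right tail of $Z$ cannot rise, whatever happens further to the left.

\begin{lem}\label{key}
Let $0<s_1<s_2<\eps$. There is $T$ such that no site $k$ and times $T\le t_1<t_2$ satisfy both of the following conditions:
\begin{itemize}
\item $Z_k(t_1)=s_1$, $Z_k(t_2)=s_2$, and $s_1\le Z_k\le s_2$ on $[t_1,t_2]$;
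\item $Z_x\le\eps$ on $[t_1,t_2]$ for all $x\ge k$.
\end{itemize}
\end{lem}

\begin{proof}
Suppose that there is a sequence of such triples $(k,t_1,t_2)$ with $t_1\to\infty$. For each triple, we shift space so that $k=0$. Below, $o(1)$ refers to this sequence, and the constants do not depend on the triple.

For $t\in[t_1,t_2]$, define $\theta(t)$ by $Z_0(t)=\zeta(-\theta(t))$. This function maps $[t_1,t_2]$ onto a fixed interval $[\theta_1,\theta_2]$, with $\theta(t_1)=\theta_1<\theta_2=\theta(t_2)$. By Lemmas \ref{energy} and \ref{zeta}, along any sequence of such times for which $\theta(t)\to\theta$, every coordinatewise limit of $Z(t)$ belongs to $\cE$ and equals $z^\theta$. This has two consequences. First, $[\theta_1,\theta_2]\subset\Theta$, so Lemma \ref{dicho} applies. Second, if we write
\[
z=z^{\theta(t)},\qquad V=Z(t)-z,
\]
then $\sup_{[t_1,t_2]}|V_x|=o(1)$ for each fixed $x$. Also, since $Z_0\ge s_1$, we have $\dot\theta^2\le C\dot Z_0^2\le C(D+e^{-2\delta t})$. Hence
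\begin{equation}\label{thetadot}
\int_{t_1}^{t_2}\dot\theta^2\,dt=o(1).
\end{equation}

\noindent\underline{Step 1: a functional which measures the position.}
Let
\[
\psi_x=\partial_\theta z_x^\theta,\qquad\chi_x=\partial_\theta\big[(z_x^\theta)^p\big]=pz_x^{p-1}\psi_x .
\]
Differentiating (\ref{rec}) gives $\psi_x=\chi_{x-1}+\chi_{x+1}$. We have $z_x=\zeta(x-\theta)$ in the right tail and $z_x=\zeta(|x|-\varphi(\theta))$ in the left tail. So Lemma \ref{zeta} yields, uniformly on $[\theta_1,\theta_2]$,
\[
z_x\le Ce^{-cp^{|x|}},\qquad|\psi_x|\le Cp^{|x|}z_x,\qquad|\partial_\theta\chi_x|\le Cp^{2|x|}z_x^p .
\]
Since $\varphi'<0$, there is also an integer $b\ge1$ such that
\begin{equation}\label{sign}
\psi_x\le-cz_x\qquad\text{for }x\le-b .
\end{equation}
Define
\[
\Gamma(\theta)=\int_{\theta_1}^\theta\sum_x\chi_x\psi_x\,d\theta',\qquad\Psi(t)=\Gamma(\theta(t))+\sum_x\chi_xV_x ,
\]
where the last sum is evaluated at $\theta(t)$. Each product $\chi_x\psi_x$ is non-negative, and $\chi_0\psi_0>0$. By dominated convergence,
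\begin{equation}\label{gain}
\Psi(t_2)-\Psi(t_1)=\Gamma(\theta_2)+o(1),\qquad\text{with }\Gamma(\theta_2)>0 .
\end{equation}
We shall contradict (\ref{gain}).

\medskip\noindent\underline{Step 2: the derivative of $\Psi$.}
Put $B_x=Z_x^p-z_x^p-pz_x^{p-1}V_x$. Taylor's formula gives
\[
B_x=p(p-1)V_x^2\int_0^1(1-s)\big((1-s)z_x+sZ_x\big)^{p-2}\,ds .
\]
Treating the cases $p\ge2$ and $p<2$ separately, we deduce that
\begin{equation}\label{breg}
cz_x^{p-1}V_x^2\le B_x\le Cz_x^{\min(p-2,0)}V_x^2 .
\end{equation}
Since $F(z)=0$ and $\psi_x=\chi_{x-1}+\chi_{x+1}$, we have the identity
\[
\sum_x\chi_xF(Z)_x=\sum_x\psi_x(Z_x^p-z_x^p)-\sum_x\chi_xV_x=\sum_x\psi_xB_x .
\]
Therefore
\[
\dot\Psi=\sum_x\big(\psi_xB_x+\dot\theta\,\partial_\theta\chi_x\,V_x\big)+O(e^{-\delta t}).
\]
For $x\le-b$, the bounds (\ref{sign}) and (\ref{breg}) show that the summand is at most
\[
-cz_x^pV_x^2+Cp^{2|x|}z_x^p\,|\dot\theta|\,|V_x|\le Cp^{4|x|}z_x^p\,\dot\theta^2 .
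\]
So no smallness of $V$ is needed on the left. For $x>-b$, we use the upper bound in (\ref{breg}) and the fact that $\sum_xp^{|x|}z_x^{\min(p-1,1)}\le C$. Altogether,
\begin{equation}\label{dPsi}
\dot\Psi\le C\Big(\sup_{x>-b}V_x^2+\dot\theta^2+e^{-\delta t}\Big).
\end{equation}

\noindent\underline{Step 3: control of $V$ to the right of $-b$.}
Let $\omega(t)=\sup_{x\ge0}|V_x(t)|$, and recall that $V_0=0$. For $x\ge0$, both $Z_x$ and $z_x$ are at most $\eps$, so $|Z_x^p-z_x^p|\le\omega/4$. For every $x$,
\begin{equation}\label{Feq}
F(Z)_x=(Z_{x-1}^p-z_{x-1}^p)+(Z_{x+1}^p-z_{x+1}^p)-V_x .
\end{equation}
Using this for $x\ge1$ gives $\omega\le2\|F(Z)\|_\infty$. In particular, $\omega(t_1)=o(1)$. Next, $\dot V_x=F(Z)_x+g_x-\psi_x\dot\theta$. By (\ref{Feq}) and variation of constants,
\[
\omega(t)\le e^{-(t-t_1)}\omega(t_1)+\int_{t_1}^te^{-(t-t')}\Big(\frac{\omega(t')}2+C|\dot\theta(t')|+Ce^{-\delta t'}\Big)dt' .
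\]
Take norms in $L^2([t_1,t_2])$. Young's convolution inequality and (\ref{thetadot}) give $\int_{t_1}^{t_2}\omega^2\,dt=o(1)$.

Finally, for $-b\le x\le0$, both $z_x$ and $Z_x$ are bounded away from $0$. So $F(Z)_x^2\le CD$ at these sites, and (\ref{Feq}) yields
\[
|V_{x-1}|\le C\big(\sqrt D+|V_x|+|V_{x+1}|\big),\qquad-b<x\le0 .
\]
By induction, $\sup_{x>-b}V_x^2\le C(\omega^2+D)$. Integrating (\ref{dPsi}), we obtain $\Psi(t_2)-\Psi(t_1)\le o(1)$. This contradicts (\ref{gain}).
\end{proof}

\begin{prop}\label{conv}
As $t\to\infty$, $Z(t)$ converges in $\ell^\infty(\Z)$ to some $z\in\cE$.
\end{prop}

\begin{proof}
Fix $0<s_1<s_2<\eps$, and take $T$ from Lemma \ref{key}. Choose $k_0$ such that $Z_x(T)=0$ for $x\ge k_0$. Suppose that some $Z_x$ with $x\ge k_0$ reaches $s_2$ after time $T$. Let $t_2$ be the first time at which this happens, say at site $k$. Let $t_1$ be the last time before $t_2$ at which $Z_k=s_1$. The triple $(k,t_1,t_2)$ contradicts Lemma \ref{key}. Hence
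\begin{equation}\label{tight}
Z_x(t)<s_2\qquad\text{for all }x\ge k_0\text{ and }t\ge T .
\end{equation}

For $k\ge k_0$, Lemma \ref{key} now shows that $Z_k$ makes only finitely many upcrossings of any interval $[s_1',s_2']\subset(0,\eps)$. So $Z_k(t)$ converges. Since
\[
Z_{x-1}^p=Z_x-Z_{x+1}^p+F(Z)_x\qquad\text{and}\qquad\|F(Z)\|_\infty\to0,
\]
every coordinate converges. In (\ref{tight}) we may take $s_2$ arbitrarily small, and the same bound holds on the left by symmetry. The convergence is thus uniform. The limit belongs to $\cE\cup\{0\}$ by Lemma \ref{energy}, and it is not $0$ by Lemma \ref{chain}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $z$ be the limit in Proposition \ref{conv}. Since $z_x>0$, the function $u_x$ is unbounded, so $x$ is visited infinitely often. Thus $\tau_n(x)$ is well defined and tends to infinity. By (\ref{dict}) and (\ref{wW}),
\begin{equation}\label{asy}
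L_n(x)\sim\Big(\frac{1-\alpha}\gamma\,z_x\,e^{\tau_n(x)}\Big)^{p+1}.
\end{equation}
For fixed $x$, it follows that $r_n(x)$ is of order $L_n(x)^{1-2\alpha}$. Lemma \ref{sync} with $\nu<1-\alpha$ then gives $r_n(x+1)/r_n(x)\to1$. Hence $\tau_n(x)-\tau_n(0)\to0$, and
\begin{equation}\label{ratio}
\frac{L_n(x)}{L_n(0)}\longrightarrow\Big(\frac{z_x}{z_0}\Big)^{p+1}.
\end{equation}

It remains to prove tightness. For $x$ and $t$ large, $Z_x(t)$ is uniformly small. By Lemma \ref{chain}, there are $k$ and $M_0$ such that any site $x\ge k$ with $L_n(x)\ge M_0$ has a neighbour with local time at least $2L_n(x)$. This neighbour cannot be $x+1$. Otherwise the same property at $x+1$, $x+2$, \dots\ would produce infinitely many sites visited by time $n$. So, for all $n$,
\begin{equation}\label{double}
L_n(x-1)\ge2L_n(x)\qquad\text{whenever }x\ge k\text{ and }L_n(x)\ge M_0 .
\end{equation}
In particular,
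\[
L_n(x)\le M_0+2^{k-x}(n+1)\qquad\text{for }x\ge k .
\]
If $n$ is the time of the first visit to a distant site $x$, then $L_n(x-1)=J_x\ge M_0+1$. The last inequality then gives $x\le C\log n$. Therefore
\begin{equation}\label{logrange}
\max_{m\le n}X_m\le C\log n\qquad\text{for }n\ge2 .
\end{equation}
These bounds and their mirror images show that
\[
\frac1n\sum_{|x|>K}L_n(x)\le C2^{-K}+o(1)\qquad\text{for all large }K .
\]
With (\ref{ratio}), this proves convergence in $\ell^1$ to $v_x=z_x^{p+1}/\sum_yz_y^{p+1}$. Equation (\ref{eqv}) is a restatement of (\ref{rec}), and the behaviour of the tails is given by Lemma \ref{zeta}.
\end{proof}

\begin{rem}\label{sharp}
The threshold $\frac12$ is sharp. Let $w(k)\sim k^\alpha$ with $0\le\alpha\le\frac12$, and consider the event that $L_n(x)/n$ has a limit $v_x>0$ for every $x$. On this event, by the law of large numbers for martingales, the frequency of jumps from $x$ to $x\pm1$ is almost surely
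\[
\frac{v_x\,v_{x\pm1}^\alpha}{v_{x-1}^\alpha+v_{x+1}^\alpha}.
\]
Each edge is crossed equally often in both directions, so (\ref{eqv}) holds. Also, $\sum_xv_x\le1$. If $\alpha<\frac12$, then (\ref{eqv}) forces $v_x>v_{x-1}$ whenever $v_{x-1}$ is small, so $v$ cannot tend to $0$. If $\alpha=\frac12$, then $\sqrt v$ is a square summable eigenvector of the adjacency operator of $\Z$, and there is no such vector. The event therefore has probability zero.
\end{rem}

\section{Growth of the range}

This section is devoted to Theorem \ref{T2}. By symmetry, it is enough to study $S_n=\max_{m\le n}X_m$. We first show that $Z(t)$ has a doubly exponential tail, down to the size of the errors in (\ref{system}).

\begin{lem}\label{tails}
There are $k$ and $T$ such that, for $t\ge T$,
\begin{align}
Z_x(t)&\le e^{-cp^x}+Ce^{-\delta t}&&\text{if }x\ge k,\label{up}\\
Z_x(t)&\ge e^{-Cp^x}&&\text{if }x\ge0\text{ and }p^x\le ct.\label{low}
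\end{align}
\end{lem}

\begin{proof}
Fix $b>0$ with $2^pb^{p-1}<1$, and let $f(t)=4\Lambda e^{-\delta t}$. By Proposition \ref{conv}, we can choose $T$ and then $k$ so that
\[
2^pf(T)^{p-1}\le\tfrac12,\qquad Z_k\le b\ \text{ on }[T,\infty),\qquad Z_x(T)=0\ \text{ for }x>k .
\]
Define $b_k=b$ and $b_{x+1}=2^pb_x^p$. This sequence is decreasing, and $b_x\le e^{-cp^x}$. For $x>k$ and $t\ge T$,
\[
(b_{x-1}+f)^p+(b_{x+1}+f)^p\le2^pb_{x-1}^p+2^pf^p\le b_x+f/2 .
\]
So $b_x+f(t)$ is a supersolution on the half-line $x>k$, and it dominates $Z$ at $x=k$ and at $t=T$. The comparison principle gives (\ref{up}).

For the lower bound, let $d_0=\min(1,z_0/2)$ and $d_{x+1}=d_x^p/4$, so that $d_x\ge e^{-Cp^x}$. For large $t$ we have $Z_0\ge d_0$ on $[t/2,t]$. Suppose that $Z_x\ge d_x$ on $[t/2+x,t]$ and that $\Lambda e^{-\delta t/2}\le d_x^p/2$. Then $\dot Z_{x+1}\ge d_x^p/2-Z_{x+1}$ on this interval, and so $Z_{x+1}\ge d_{x+1}$ on $[t/2+x+1,t]$. This induction can be continued as long as $p^x\le ct$, which proves (\ref{low}).
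\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
We treat the two bounds separately.

\medskip\noindent\underline{Lower bound.}
Let $n$ be large, and put $t=\tau_n(0)$ and $\rho=r_n(0)$. By (\ref{asy}) and Theorem \ref{T1},
\[
t=\frac{\log n}{p+1}+O(1).
\]
Let $K$ be the largest integer with $p^K\le c_1t$. By (\ref{low}), we can fix $c_1>0$ so small that
\[
Z_x(t')\ge e^{-\beta t/2}\qquad\text{for }0\le x\le K\text{ and }|t'-t|\le1 ,
\]
where $\beta=1/(4p)$ as in the proof of Proposition \ref{ode}.

We prove by induction on $x\le K$ that $|r_n(x)-\rho|\le Cx\rho e^{-t/2}$ and that $L_n(x)$ is $t$-large, where $C$ is the constant in (\ref{synct}). The first property is trivial for $x=0$. If it holds at $x$, then $|\tau_n(x)-t|\le1$, because $K=O(\log t)$. So (\ref{dict}) gives $L_n(x)\ge ce^{(p+1)(1-\beta/2)t}$, which is $t$-large. Then (\ref{synct}) gives the first property at $x+1$.

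In particular, $K$ has been visited by time $n$. Hence
\[
S_n\ge K=\frac{\log\log n}{\log p}+O(1).
\]

\noindent\underline{Upper bound.}
Let $T_j$ be the time of the $2^j$-th visit to $0$, which is almost surely finite by Theorem \ref{T1}. Lemmas \ref{total} and \ref{typeI} give $\E[r_{T_j}(x)]\le C2^{j(1-2\alpha)}$ for all $x$, with a deterministic constant. By Markov's inequality and the Borel--Cantelli lemma, almost surely, for all large $j$,
\begin{equation}\label{BC}
r_{T_j}(x)\le2^{j(1-2\alpha)/2}\qquad\text{for }0\le x\le j^2 .
\end{equation}

Let $n$ be the time of the first visit to a distant site $x>0$, and let $j$ satisfy $T_j\le n<T_{j+1}$. By Theorem \ref{T1}, $n$ is of order $2^j$, and by (\ref{logrange}), $x\le j^2$. So (\ref{BC}) gives
\[
\sigma_x=r_n(x)\le Cn^{(1-2\alpha)/2}.
\]
In view of (\ref{sigJ}), there is $c_2>0$ such that
\[
L_n(x-1)=J_x\ge n^{c_2}.
\]

Set $y_n=\log\log n/\log p+A$. If the constant $A$ is large enough, (\ref{up}) shows that $Z_y(t)\le Ce^{-\delta t}$ for all $y\ge y_n$ and all times $t\ge T$ in the range allowed by Lemma \ref{chain}. Suppose that $y\ge y_n$ and $M=L_n(y)\ge n^{c_2}$. Lemma \ref{chain} then gives
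\[
(M/M')^\alpha\le CM^{-\delta(p-1)/(p+1)},
\]
where $M'$ is the larger of the two neighbouring local times. By (\ref{double}), $M'=L_n(y-1)$. So there is $c_3>0$ such that, for $n$ large,
\[
L_n(y-1)\ge n^{c_3}L_n(y).
\]
Apply this successively at $y=x-1,x-2,\ldots$, for as long as $y\ge y_n$. No local time exceeds $n+1$, so the number of steps is bounded. Hence $x\le y_n+C$.

This bounds $S_n$ at the times when it increases. Since $y_n$ is increasing, the bound holds for all large $n$, and the proof is complete.
\end{proof}

\end{document}
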